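\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Blow-up for the $n$-harmonic map heat flow]{Classification of finite time blow-up for the equivariant $n$-harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The gradient flow of the conformally invariant energy $\int|\nabla u|^n$ is known to develop singularities in finite time. For $n\ge3$ the flow is degenerate, and no classification of its singularities has been available.

We classify them for equivariant maps from the ball $B^n$ to the sphere $S^n$, for all $n\ge3$ and all initial data that cross the poles finitely many times. Exactly one bubble forms. Its scale is asymptotic to $c(T-t)^{\nu_k}$, where $k$ is the number of crossings of the south pole that collapse at the singular point. We also determine the leading term of the limit map and show that every $k\ge1$ occurs. The exponents $\nu_k$ come from a nonlinear eigenvalue problem. In contrast with the case $n=2$, there are no logarithmic corrections, and $\nu_k$ increases to a finite limit.

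The proof combines a shooting argument, a construction of special solutions, and a monotone count of the intersections of two solutions relative to the pole.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and background}

\subsection{The problem}
Let $n\ge3$ and let $B^n$ be the unit ball of $\R^n$. We study maps $u(\cdot,t):B^n\to S^n$ that solve
\begin{equation}\label{flow}
u_t=\operatorname{div}(|\nabla u|^{n-2}\nabla u)+|\nabla u|^nu .
\end{equation}
This is the gradient flow of $\frac1n\int|\nabla u|^n$. We take $u=(\frac xr\sin h,\cos h)$ with $h=h(r,t)$ and $r=|x|$. Writing $s=\log r$, so that $h_s=rh_r$, we obtain
\begin{equation}\label{eq}
r^nh_t=\bigl(L_p(h,h_s)\bigr)_s-L_h(h,h_s),\qquad
L(h,p)=\tfrac1n\bigl(p^2+(n-1)\sin^2h\bigr)^{n/2}.
\end{equation}
The equation is invariant under $h\mapsto-h$, $h\mapsto h+\pi$ and $(r,t)\mapsto(\ell r,\ell^nt)$. Its steady states include the poles $j\pi$ and the bubbles
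$$Q_\lambda(r)=2\arctan(r/\lambda),\qquad\lambda>0.$$

A weak solution of \eqref{eq} on $[0,R]\times I$ is called \emph{regular} if $h$ and $h_r$ are continuous, $h(0,t)\in\pi\Z$, and $h_t\in L^2(r^{n-1}dr\,dt)$ on compact time intervals. It is \emph{nondegenerate} if $|\nabla u|^2=h_r^2+(n-1)r^{-2}\sin^2h$ never vanishes. By a solution of the problem
\begin{equation}\label{IBVP}
\eqref{eq}\ \text{ in }(0,1)\times(0,T),\qquad h(0,t)=0,\quad h(1,t)=h_0(1),\quad h(\cdot,0)=h_0,
\end{equation}
we mean a regular solution on $[0,1]\times[0,T)$ that satisfies the energy inequality
$$\frac1n\int|\nabla u(t)|^n+\int_0^t\!\!\int|u_t|^2\le\frac1n\int|\nabla u(0)|^n.$$
It \emph{blows up} at $T<\infty$ if $\|\nabla u(t)\|_\infty$ is unbounded as $t\to T$.

\subsection{Known results on blow-up}
For $n=2$, \eqref{flow} is the harmonic map heat flow, and finite time blow-up was found by Chang, Ding and Ye \cite{CDY}. Bubble trees do not form in this symmetry class \cite{vdH,Kim}. Van den Berg, Hulshof and King \cite{BHK} predicted the scales
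\begin{equation}\label{rates2}
\lambda(t)\sim c\,(T-t)^k|\log(T-t)|^{-2k/(2k-1)},\qquad k=1,2,\dots,
\end{equation}
and Rapha\"el and Schweyer \cite{RS} constructed such solutions. For the dynamics in higher equivariance classes, see \cite{KM,JK}.

For $n\ge3$, Hungerb\"uhler \cite{Hu} constructed global weak solutions with finitely many singular times and conjectured that singularities do occur. Chen, Cheung, Choi and Law \cite{CCCL} proved this for \eqref{IBVP} with $n=3$. Cheung and Hong \cite{CH} proved it for all $n\ge3$, with targets that are connected sums with a torus. These proofs use subsolutions or topological obstructions, and they do not identify the blow-up rate.

\subsection{Known results on the classification of rates}
For the supercritical Fujita equation, Herrero and Vel\'azquez \cite{HV} constructed solutions with a sequence of type II rates. Matano \cite{Ma07} and Mizoguchi \cite{Mi11} showed that these rates describe radial type II blow-up up to constants. They applied the braid group to three solutions introduced in \cite{Mi07}. Mizoguchi and Souplet \cite{MS} classified gradient blow-up for the viscous Hamilton--Jacobi equation by the number of vanishing intersections, and obtained exact asymptotics.

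In those problems the exponents are read off from the linearization at a singular steady state. Here the relevant steady state is the pole $h=\pi$, where the linearized diffusion vanishes. The situation is closer to the focusing problems for degenerate diffusion \cite{AG,GV,BV}, whose exponents are nonlinear eigenvalues.

\section{Main results: blow-up rates and profiles}

\subsection{Main theorem}
Set $\gamma_*=n/(n-2)$. We assume that
\begin{equation}\label{hyp}
h_0-\pi\ \text{ and }\ h_0+\pi\ \text{ change sign finitely many times.}
\end{equation}
This holds for all analytic and all piecewise monotone data. We say that $h$ has \emph{$k$ vanishing intersections} at $(0,T)$ if, for some $R>0$ and all $t$ close to $T$, the function $h(\cdot,t)-\pi$ has exactly $k$ zeros in $(0,R]$, and these are simple and tend to $0$ as $t\to T$.

\begin{thm}\label{main}
Let $n\ge3$. There are numbers
$$1<\gamma_1<\gamma_2<\cdots,\qquad\sup_k\gamma_k<\gamma_*,\qquad
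\nu_k:=\frac{\gamma_k+1}{n-(n-2)\gamma_k},$$
depending only on $n$, with the following properties.

\smallskip
(i) Let $h$ solve \eqref{IBVP}, assume \eqref{hyp}, and suppose that $h$ blows up at $T<\infty$. Then $h(r,T)=\lim_{t\to T}h(r,t)$ exists for $r>0$. After replacing $h$ by $-h$ if necessary, $h$ has $k\ge1$ vanishing intersections at $(0,T)$. With $\lambda(t)=2/h_r(0,t)$, there are $c_1,c_2>0$ such that
\begin{equation}\label{rate}
\lim_{t\to T}\frac{\lambda(t)}{(T-t)^{\nu_k}}=c_1,\qquad
\lim_{r\to0}\frac{h(r,T)-\pi}{r^{\gamma_k}}=(-1)^{k-1}c_2 .
\end{equation}
Moreover, as $t\to T$,
\begin{equation}\label{bubble}
\lambda(t)\|\nabla u(t)\|_\infty\to2\sqrt n,\qquad
h(\cdot,t)-Q_{\lambda(t)}\to h(\cdot,T)-\pi\quad\text{uniformly on }(0,1].
\end{equation}

(ii) For every $k\ge1$ there is a solution of \eqref{IBVP}, with smooth initial map satisfying \eqref{hyp}, that blows up with $k$ vanishing intersections.
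\end{thm}

\begin{rem}
(a) The exponents satisfy $1<\nu_1<\nu_2<\cdots<\nu_\infty:=\lim\nu_k<\infty$. Hence every solution in (i) obeys $\|\nabla u(t)\|_\infty=o((T-t)^{-\nu_\infty})$. By \eqref{rates2}, no such universal power exists for $n=2$.

(b) If $h_0$ is monotone, then $k=1$, because the number of crossings cannot increase.

(c) The numbers $\gamma_k$ are defined by the ordinary differential equation \eqref{ode} below. We have no closed formula for them. We do not treat data that violate \eqref{hyp}, or maps without symmetry.
\end{rem}

\subsection{Ideas of the proofs}
We begin with a formal argument. Outside the bubble, $v\approx\pi-h$ is small and nearly solves the equation with flat target,
\begin{equation}\label{flat}
r^nv_t=A(v):=\bigl(L^0_p(v,v_s)\bigr)_s-L^0_v(v,v_s),\qquad L^0(v,p)=\tfrac1n\bigl(p^2+(n-1)v^2\bigr)^{n/2}.
\end{equation}
This equation has two independent scalings. For $\gamma\in[1,\gamma_*)$ put
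\begin{equation}\label{exps}
\beta=\frac1{n-(n-2)\gamma},\qquad\alpha=\gamma\beta,\qquad\nu=\alpha+\beta,\qquad\xi=\frac r{(T-t)^\beta}.
\end{equation}
Then $v=(T-t)^\alpha f(\xi)$ solves \eqref{flat} if and only if
\begin{equation}\label{ode}
A(f)=\beta\xi^n(f'-\gamma f),\qquad{}'=\xi\,\frac d{d\xi}.
\end{equation}
Matching with the tail $\pi-Q_\lambda\approx2\lambda/r$ asks for $f\sim1/\xi$ at $0$, and gives $2\lambda\approx(T-t)^\nu$. A finite nonzero limit at $t=T$ asks for $f\sim c\,\xi^\gamma$ at infinity. These two conditions select $\gamma$.

Section \ref{secaux} shows that near any singularity the solution is nondegenerate and takes values in $(0,2\pi)$, up to sign. Section \ref{secode} finds a profile $f$ with $k$ zeros for every $k$. Section \ref{secspecial} turns it into an exact solution of \eqref{eq}, using a degree argument of the type introduced in \cite{HV}.

Sections \ref{seccount} and \ref{secclass} compare a general solution with this special one. The comparison of three solutions, one of which is made to blow up slightly earlier, is due to \cite{Mi07,Ma07,Mi11}. We replace the braid computation of those papers by an elementary monotone count. From \cite{MS} we take the use of special solutions controlled on arbitrarily long intervals, and the argument that excludes oscillation of the constant in the rate.

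Throughout, $c$ and $C$ denote positive constants, and $F\asymp G$ means $cG\le F\le CG$.

\section{Auxiliary results: comparison and local structure of singularities}\label{secaux}

\subsection{Forms of the equation and regularity}
Where $\nabla u\ne0$, the right-hand side of \eqref{eq} equals
\begin{equation}\label{expanded}
(n-1)\bigl(h_s^2+(n-1)\sin^2h\bigr)^{\frac{n-4}2}
\Bigl[(h_s^2+\sin^2h)(h_{ss}-\sin h\cos h)+(n-2)\sin h\cos h\,(h_s^2-\sin^2h)\Bigr].
\end{equation}
Multiplying \eqref{eq} by $h_s$ gives
\begin{equation}\label{poho}
r^nh_th_s=\partial_sH(h,h_s),\qquad
H=pL_p-L=\tfrac{n-1}n\bigl(p^2+(n-1)\sin^2h\bigr)^{\frac{n-2}2}(p^2-\sin^2h).
\end{equation}
We write $H^0=pL^0_p-L^0$ for its flat analogue. Put
$$G(P)=\tfrac{n-1}n(P^2+n-1)^{\frac{n-2}2}(P^2-1),\qquad
a(P)=\frac{G'(P)}P=(n-1)(P^2+1)(P^2+n-1)^{\frac{n-4}2}.$$
For $0<h<2\pi$ let $v=2\cot(h/2)$ and $q=(1+v^2/4)^{-1}$. Then $\sin h=qv$ and $\cos h=-1+qv^2/2$. The equations for $v$ and $z=\log|v|$ are
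\begin{align}
r^nv_t&=q^{n-2}\bigl[A(v)-\tfrac n2\,qv\,H^0(v,v_s)\bigr],\label{eqv}\\
r^nz_t&=|\sin h|^{n-2}\bigl[a(z_s)z_{ss}-n\cos h\;G(z_s)\bigr].\label{eqz}
\end{align}
Replacing $\sin h$ by $v$ and $\cos h$ by $-1$ in \eqref{eqz} gives \eqref{flat}.

We use three standard facts.

\smallskip
(R1) Regard $\omega=(h-h(0,t))/r$ as a radial function on $\R^{n+2}$. By \eqref{expanded} it solves an equation $\omega_t=\mathfrak a(x,\omega,\nabla\omega)\Delta\omega+\mathfrak b(x,\omega,\nabla\omega)$, where $\mathfrak a>0$ and $\mathfrak b$ are smooth wherever $\nabla u\neq0$. Hence smooth nondegenerate data with a constant boundary value give a local classical solution. It depends continuously on the data, and it continues as long as $\omega$ is bounded in $C^1$ and $|\nabla u|$ is bounded below \cite{LSU}.

(R2) A nondegenerate solution is analytic in $r$ at interior points \cite{Fr}.

(R3) If a weak solution of \eqref{flow} satisfies $|\nabla u|\le M$ in a backward cylinder, then $\nabla u$ is H\"older continuous in smaller cylinders. The bound depends only on $n$, $M$ and the cylinders \cite{DF}, \cite[Chapter IX]{DB}.

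\subsection{Comparison and zero number}

\begin{lem}\label{comp}
Let $h_1$ be a regular subsolution and $h_2$ a regular supersolution in a compact domain $\{r_1(t)\le r\le r_2(t),\ t_1\le t\le t_2\}$. Then every connected component of $\{h_1>h_2\}$ meets the parabolic boundary.
\end{lem}

\begin{proof}
Suppose a component $K$ does not, and test the inequalities with $\phi=(h_1-h_2)\mathbf 1_K$. Since the Hessian of $\frac1n|\cdot|^n$ is at least $|\cdot|^{n-2}$ times the identity,
$$D^2L(h,p)[(\phi,\phi_s),(\phi,\phi_s)]\ge(n-1)\bigl(p^2+(n-1)\sin^2h\bigr)^{\frac{n-2}2}\cos(2h)\,\phi^2 .$$
If $K$ approaches $r=0$, then $h_1$ and $h_2$ take the same value in $\pi\Z$ there, so $\cos2h>0$ between them for small $r$. Elsewhere the right-hand side is at least $-Cr^n\phi^2$. Hence $\frac d{dt}\int r^n\phi^2ds\le C\int r^n\phi^2ds$, and $\phi=0$.
\end{proof}

By the Jordan curve theorem, as in \cite{Ma82}, the lemma implies the following \emph{zero number property} for two solutions. Suppose that on each lateral side $h_1-h_2$ vanishes either identically or nowhere. Then the sequence of signs of $(h_1-h_2)(\cdot,t_2)$, read from left to right, is a subsequence of the one at time $t_1$. In particular the number of sign changes does not increase.

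\begin{lem}\label{grad}
Let $h$ be a regular solution on $[0,R]\times[t_1,t_2]$ with $h(R,\cdot)$ constant. Let $0<r_0<R$ and $I=[r_0/2,2r_0]\cap(0,R]$. If $|h|\le M$ on $I\times[t_1,t_2]$ and $|h_s(\cdot,t_1)|\le M$ on $I$, then $|h_s(r_0,t_2)|\le KM$ with $K=K(n)$.
\end{lem}

\begin{proof}
Let $U$ be the steady state with $U(r_0)=h(r_0,t_2)$ and $U_s(r_0)=KM$, where $K$ is large. Since $H(U,U_s)$ is constant, $U_s\ge cKM\ge10M$ while $|U|\le2M$. So $U$ runs from $-2M$ to $2M$ on a subinterval of $[r_0/2,2r_0]$, which we cut at $R$ if necessary. There $h(\cdot,t_1)-U$ is decreasing. By the zero number property, $h(\cdot,t_2)-U$ cannot pass from negative to positive values. Thus $h_s(r_0,t_2)\le KM$, and the same holds for $-h$.
\end{proof}

A solution of \eqref{IBVP} satisfies $|h|\le m\pi$ for some integer $m$, by comparison with the poles. Hence $|h_s|\le C$ up to time $T$.

\subsection{Propagation towards the origin}

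\begin{lem}\label{invade}
Given $\delta\in(0,1)$ and an integer $m\ge1$, there are $C,c>0$ with the following property. Let $h$ be a regular solution on $[0,\rho]\times[t_1-C\rho^n,t_1]$ with $h(0,t)=0$ and $|h|\le m\pi$. If $h(\rho,t)>j\pi+\delta$ on this time interval for some $j\in\Z$, then
$$h(r,t_1)\ge j\pi+c\,r/\rho\qquad\text{for }0\le r\le\rho .$$
In particular $j\le0$.
\end{lem}

\begin{proof}
By scaling, $\rho=1$. It suffices to gain one level at a time, starting from $h\ge-m\pi$. After adding a multiple of $\pi$, we therefore assume $h\ge-\pi$ initially and $h(1,t)>\delta$. The bound $h\ge-\pi$ persists by Lemma \ref{comp}. We show that $h\ge cr$ after a time depending only on $\delta$. Fix $\gamma\in(1,\gamma_*)$.

\smallskip
{\bf Step 1.} \emph{A front that reaches the origin.}
For $p>|\sin\theta|$ we have $H(\theta,p)\asymp p^{n-1}(p-|\sin\theta|)$ and $H_p\asymp p^{n-1}$. Thus
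\begin{equation}\label{pH}
c\bigl(|\sin\theta|+H^{1/n}\bigr)\le p\le|\sin\theta|+CH^{1/n}.
\end{equation}
Let $\kappa>0$ be small. Since $n\ge3$, there is a smooth function $\Phi$ on $\R$ with
$$\Phi(-\infty)>0,\qquad\Phi'(x)\asymp(1+|x|)^{1-n}\ \text{ for }x\le1,\qquad\Phi(x)=\kappa x^n\ \text{ for }x\ge1.$$
For $\theta\in[-\pi,\delta]$ and $\eps>0$, define $p(\theta,\eps)>|\sin\theta|$ and $\Sigma(\theta,\eps)$ by
$$H(\theta,p)=\eps^n\Phi(\theta/\eps),\qquad\Sigma(\theta,\eps)=-\int_\theta^\delta\frac{d\theta'}{p(\theta',\eps)}.$$
Define $\underline h$ by $s=\Sigma(\underline h,\eps(t))$, so that $\underline h_s=p$. By \eqref{poho}, $\underline h$ is a subsolution if
\begin{equation}\label{subsol}
r^np\,|\Sigma_\eps|\,|\eps'|\le\eps^{n-1}\Phi'(\theta/\eps),\qquad r=e^{\Sigma}.
\end{equation}

For $\theta\ge\eps$ we have $\Sigma_\eps=0$, so \eqref{subsol} holds. Also $p\le\gamma\theta$ by \eqref{pH}, if $\kappa$ is small. Hence
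\begin{equation}\label{static}
r\le(\theta/\delta)^{1/\gamma}\qquad\text{for }\theta\ge\eps.
\end{equation}
For $\theta<\eps$ we have $p\asymp|\sin\theta|+\eps$ and $|p_\eps|\le C(\eps/p)^{n-1}$, so $|\Sigma_\eps|\le C/\eps$. Integrating $1/p\ge1/(|\theta|+C\eps)$ and using \eqref{static} gives
$$r\le C\min(1,\eps^{1/\gamma})\,\frac\eps{\eps+|\theta|}.$$
The left side of \eqref{subsol} is therefore at most $C\min(1,\eps^{n/\gamma})\eps^{n-1}(\eps+|\theta|)^{1-n}|\eps'|$. The right side is at least $c\,\eps^{2n-2}(\eps+|\theta|)^{1-n}$. So \eqref{subsol} holds if
$$\eps'=-c\,\eps^{n-1}(1+\eps^{-n/\gamma})$$
with $c$ small. Since $n-1>1$ and $n-1-n/\gamma<1$, a solution of this equation goes from $+\infty$ to $0$ in finite time.

When $\eps$ is large, the domain of $\underline h$ is a short interval next to $r=1$, on which $h>\delta\ge\underline h$. At its left end $\underline h=-\pi\le h$. Lemma \ref{comp} and \eqref{static} give $h\ge\delta r^\gamma$ at the time when $\eps=0$.

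\smallskip
{\bf Step 2.} \emph{A positive slope.}
Now define $\underline h$ by $\tan(\underline h/2)=\frac\delta4\,r(r^2+b(t))^{(\gamma-1)/2}$ with $0\le b\le1$. Then $\underline h\le\delta$, and $\underline h\le\delta r^\gamma$ when $b=0$. The function $y=\log\tan(\underline h/2)$ satisfies
$$y_{ss}\ge0,\qquad y_s-1=\frac{(\gamma-1)r^2}{r^2+b},\qquad y_t=\frac{(\gamma-1)b'}{2(r^2+b)}.$$
By \eqref{eqz}, $\underline h$ is a subsolution if $r^ny_t\le c\,\underline h^{n-2}(y_s-1)$. This holds when $b'=c\,b^{(\gamma-1)(n-2)/2}$ with $c$ small. The exponent is less than $1$, so $b$ can go from $0$ to $1$ in finite time. Lemma \ref{comp} completes the proof.
\end{proof}

\subsection{Structure of a solution near a singularity}
Let $h$ solve \eqref{IBVP} and blow up at $T$. Put $\mathcal D(t)=\int_t^T\!\int_0^1h_t^2r^{n-1}dr\,dt$, which tends to $0$ as $t\to T$. If $|h(r,t')-h(r,t)|=d$, the bound on $h_s$ shows that this difference is at least $d/2$ on an $s$-interval of length $cd$. The Cauchy--Schwarz inequality then gives
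\begin{equation}\label{osc}
|h(r,t')-h(r,t)|^3\le C\,\frac{t'-t}{r^n}\,\mathcal D(t),\qquad t<t'<T.
\end{equation}
So $h$ extends continuously to $(0,1]\times\{T\}$. Since $h(\cdot,T)$ is Lipschitz in $s$ and $\int|\sin h(\cdot,T)|^nds<\infty$, the limit $h(0+,T)$ exists and belongs to $\pi\Z$.

\begin{lem}\label{one}
After replacing $h$ by $-h$ if necessary, $h(0+,T)=\pi$. For each $\delta\in(0,1)$ there is $c>0$ such that, for all $(\rho,t)$ close to $(0,T)$ with $\rho>0$ and $t<T$:
\begin{itemize}
\item[(a)] $0<h(\rho,t)<\pi+\delta$;
\item[(b)] if $h(\rho,t)\ge\delta$, then $h(r,t)\ge c\,r/\rho$ on $[0,\rho]$;
\item[(c)] if $h(\rho,t)\le\pi-\delta$, then $h(\cdot,t)<\pi$ on $[0,\rho]$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{osc}, the oscillation of $h(\rho,\cdot)$ on $[t-C\rho^n,t]$ tends to $0$ as $(\rho,t)\to(0,T)$. Apply Lemma \ref{invade} to $\pm h$, with $\delta/2$ and $j=1,0,-1$. This gives $|h|<\pi+\delta$, and also (b) and (c) for both $h$ and $-h$. In particular $|h(0+,T)|\le\pi$.

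Suppose $h(0+,T)=0$. Then $|h(\rho,t)|\le1$ on $[t_1,T)$ for some small $\rho$ and some $t_1$ close to $T$. By (c), $|h(\cdot,t_1)|<\pi$ on $[0,\rho]$. Lemma \ref{comp} gives $|h|\le Q_\lambda$ on $[0,\rho]\times[t_1,T)$ for a small $\lambda$. Thus $|h|\le Cr$, and $|h_r|\le C$ by Lemma \ref{grad}. This contradicts blow-up.

So we may assume $h(0+,T)=\pi$. Applying (b) with a fixed small $\rho$ gives the positivity in (a).
\end{proof}

We call $h$ a \emph{$k$-solution} on $[0,R]\times[t_1,T)$ if it has the following properties:
\begin{itemize}
\item $h$ is regular and nondegenerate, with $h(0,t)=0$ and $0<h<2\pi$ for $r>0$;
\item $h$ extends continuously to $(0,R]\times\{T\}$, and $h(R,t)\ne\pi$ for $t\in[t_1,T]$;
\item $h(\cdot,t)-\pi$ has exactly $k$ zeros for each $t<T$, and they tend to $0$ as $t\to T$.
\end{itemize}

\begin{prop}\label{ksol}
In the setting of Lemma \ref{one}, assume \eqref{hyp}. There is $k\ge1$ such that $h$ is a $k$-solution on $[0,R]\times[t_R,T)$ for arbitrarily small values of $R$ and suitable $t_R<T$.
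\end{prop}

\begin{proof}
By the zero number property, $h(\cdot,t)-\pi$ has a constant finite number $m$ of sign changes on $[0,1]$ for $t$ in some interval $[t_1,T)$. Choose $r_*>0$ with $h(\cdot,t_1)<\pi$ on $[0,r_*]$.

\smallskip
{\bf Step 1.} \emph{Small solutions are almost stationary.}
Let $\psi$ be a smooth odd function with only simple zeros in $[0,1]$, such that $\psi(r_*)>0$ and $\psi(1)\neq0$. We require that on $[r_*,1]$ it has exactly $m$ zeros and satisfies $\psi\cdot(h(\cdot,t_1)-\pi)\le0$. Its shape on $(0,r_*)$ is otherwise free.

Let $U$ be the solution with $U(\cdot,t_1)=\pi+\eps\psi$ and constant boundary values. Consider the equation in (R1) for $(U-\pi)/(\eps r)$ in the time variable $\eps^{n-2}(t-t_1)$. Its coefficients are smooth in $\eps$ up to $\eps=0$. Hence, for small $\eps$, $U$ exists on $[t_1,T]$ and $(U-\pi)/\eps\to\psi$ in $C^1$, uniformly in $t$. At time $t_1$ the difference $h-U$ has $m$ sign changes. So it has at most $m$ at later times.

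\smallskip
{\bf Step 2.} \emph{Zeros in $(0,r_*)$ are simple.}
Suppose $h=\pi$ and $h_r=0$ at a point $(r_0,t_0)\in(0,r_*)\times(t_1,T)$. Choose $m+1$ points at which $h(\cdot,t_0)-\pi$ alternates in sign, the first one to the left of $r_0$. For small $\eps$, the difference $h-U$ has the same signs at these points.

Take $\psi$ with $\psi(r_0)=0$. By adding a small multiple of a bump function to $\psi$ and using the intermediate value theorem, we arrange that $U(r_0,t_0)=\pi$. Then $h-U$ changes sign at $r_0$, in a direction that we can prescribe through the sign of $\psi'(r_0)$. One of the two directions gives at least $m+2$ sign changes, which contradicts Step 1.

\smallskip
{\bf Step 3.} \emph{Conclusion.}
Suppose $h(\cdot,T)\equiv\pi$ on an interval in $(0,r_*)$. If $\psi$ has $m+1$ zeros inside this interval, then $h-U$ has more than $m$ sign changes for $t$ close to $T$. This is impossible, so there are arbitrarily small $R$ with $h(R,T)\ne\pi$.

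For such $R$, the number of zeros of $h(\cdot,t)-\pi$ in $(0,R)$ is eventually a constant $k(R)$. It is nondecreasing in $R$, so $k(R)=k$ for all small such $R$. This shows that these $k$ zeros tend to $0$. Nondegeneracy follows from Step 2 and Lemma \ref{one}(a),(b). Finally, if $k=0$, then $h\le Q_\lambda$ near $(0,T)$ for a small $\lambda$, by comparison. This contradicts $h(0+,T)=\pi$.
\end{proof}

\section{Self-similar profiles}\label{secode}

\begin{prop}\label{profiles}
There are $1<\gamma_1<\gamma_2<\cdots$ with $\sup_k\gamma_k<\gamma_*$ such that, for $\gamma=\gamma_k$, equation \eqref{ode} has a solution $f$ on $(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] Near $0$, $\xi f$ is an analytic function of $\xi^{2n-2}$ with value $1$ at $0$.
\item[(ii)] $f$ has exactly $k$ zeros, and they are simple.
\item[(iii)] As $\xi\to\infty$, $\xi^{-\gamma}f\to c_f\ne0$, and $f'/f$ and $(f'/f)'$ are bounded.
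\end{itemize}
\end{prop}

\begin{proof}
Here $s=\log\xi$ and $1\le\gamma<\gamma_*$. Where $f\ne0$, put $X=f'/f$ and $Y=\beta\xi^n|f|^{2-n}$. By the flat form of \eqref{eqz}, equation \eqref{ode} becomes
\begin{equation}\label{XY}
a(X)X'=Y(X-\gamma)-nG(X),\qquad Y'=(n-2)(\gamma_*-X)Y .
\end{equation}
At a point where $X'=0$,
\begin{equation}\label{turn}
a(X)X''=(n-2)Y(\gamma_*-X)(X-\gamma).
\end{equation}

{\bf Step 1.} \emph{Reaching a zero.}
Suppose $X'<0$ at a point where $X\le\gamma$. By \eqref{turn}, $X'$ stays negative. Since $Y$ grows exponentially, $X$ falls below $-2$. After that $X'\le-cX^2$, so $X\to-\infty$ at a finite value of $s$.

While $X\le-2$, we have $H^0(f,f')\asymp|f'|^n$, and $(H^0)'=\beta\xi^nf'(f'-\gamma f)$ lies between $0$ and $C(H^0)^{2/n}$. Hence $f'$ has a finite nonzero limit, and $f$ reaches a simple zero.

The equilibrium $(-1,0)$ of \eqref{XY} has eigenvalues $n$ and $2n-2$. Its strong unstable manifold carries an orbit that is analytic in $x=\xi^{2n-2}$ and continuous in $\gamma$, with
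$$Y=\beta x+O(x^2),\qquad X=-1-\frac{(1+\gamma)\beta}{(n-2)a(1)}\,x+O(x^2).$$
This orbit defines a solution $f_\gamma$ that satisfies (i). By the above, $f_\gamma$ has a first zero.

\smallskip
{\bf Step 2.} \emph{Arcs.}
After a simple zero, the orbit starts again from $X=+\infty$. By scaling, it is determined by the value $\eta$ of $\beta\xi^n|f'|^{2-n}$ at the zero, and $Y\sim\eta X^{n-2}$. Let the \emph{arc} $\Gamma(\gamma,\eta)$ be this orbit, followed as long as $X'<0$ and $X>\gamma$. It lies below the curve
$$\mathcal N:\quad Y=nG(X)/(X-\gamma).$$

Suppose the arc continues for all large $s$, so that $X$ has a limit. A limit above $\gamma_*$ would give $Y\to0$ and $X'\le-c$. A limit in $(\gamma,\gamma_*)$ would give $Y\to\infty$, although the arc lies below $\mathcal N$. Using also \eqref{turn}, we are left with three cases.
\begin{itemize}
\item The arc \emph{passes}: it reaches $X=\gamma$ at a finite $s$.
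\item The arc \emph{stalls}: it ends on $\mathcal N$ with $X\in(\gamma,\gamma_*)$ and $X''>0$, or it tends to the equilibrium $E\in\mathcal N$ with $X=\gamma_*$.
\item The arc is \emph{critical}: $X\to\gamma$ and $Y\to\infty$ as $s\to\infty$.
\end{itemize}
We record four properties.

(a) \emph{For $\gamma=1$ all arcs stall. For $\gamma$ close to $\gamma_*$ all arcs pass.}
If $\gamma=1$, the line $X=1$ is invariant and $\mathcal N$ is bounded near it, which proves the first claim. For the second, note that $Y$ decreases while $X>\gamma_*$. So every arc satisfies $Y\le Y_1:=nG(\gamma_*+1)$ for $\gamma_*\le X\le\gamma_*+1$. If $\gamma$ is close to $\gamma_*$, then $X'\le-c$ for $\gamma\le X\le\gamma_*+1$ and $Y\le2Y_1$. The arc therefore crosses the thin strip $\gamma\le X\le\gamma_*$ before $Y$ can reach $2Y_1$.

(b) \emph{Passing and stalling are open conditions on $(\gamma,\eta)$.}
This follows from transversality, except for arcs that tend to $E$. The Jacobian at $E$ has positive determinant. If an orbit tends to $E$ with $X$ monotone, the eigenvalues are real, and hence both negative. Nearby orbits then tend to the sink $E$ within $\{X>\gamma\}$, so their arcs stall.

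(c) \emph{If $\Gamma(\gamma,\eta)$ passes and $\eta'<\eta$, then $\Gamma(\gamma,\eta')$ passes.}
Arcs are disjoint graphs over $X$. The lower arc can therefore neither approach $\mathcal N$ nor have $Y\to\infty$.

(d) \emph{For each $\gamma$, at most one arc is critical.}
A critical arc eventually lies in the region $0<X-\gamma\le C/Y$. Write $dX/dY$ from \eqref{XY}. In this region, for large $Y$, it is an increasing function of $X$. So the distance between two distinct solutions $X(Y)$ cannot tend to $0$.

\smallskip
{\bf Step 3.} \emph{Shooting.}
Let $\eta_1(\gamma)$ be the parameter at the first zero of $f_\gamma$. If the $j$-th arc passes, Step 1 gives a next zero, with parameter $\eta_{j+1}(\gamma)$. Let $m(\gamma)\le\infty$ be the index of the first arc that does not pass. By (b), $m$ is lower semicontinuous, and it is locally constant where its last arc stalls. By (a), $m=1$ near $\gamma=1$ and $m=\infty$ near $\gamma_*$.

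Suppose $j=m(\bar\gamma)$ is finite and the $j$-th arc is critical. We claim that $m\le j+1$ near $\bar\gamma$. Put $\bar\eta=\eta_j(\bar\gamma)+1$. By (c) and (d), $\Gamma(\bar\gamma,\bar\eta)$ stalls. By (b) and (c), no arc with $\eta\ge\bar\eta$ passes when $\gamma$ is close to $\bar\gamma$.

Now let $\gamma\to\bar\gamma$ through values for which the $j$-th arc passes. By continuous dependence, its value of $Y$ at $X=\gamma$ tends to infinity, and $Y$ keeps increasing up to the next zero. If $\eta_{j+1}(\gamma)$ stayed bounded along a sequence, then solving \eqref{ode} backwards from that zero would give a bounded value of $Y$ shortly before it. Hence $\eta_{j+1}(\gamma)\to\infty$, and the claim follows.

Define $\gamma_k=\max\{\gamma:m(\gamma)\le k\}$. These numbers exceed $1$ and are bounded away from $\gamma_*$. Since $m$ is not locally constant at $\gamma_k$, the last arc there is critical, and the claim gives $m(\gamma_k)=k$. This proves (ii) and the strict monotonicity of $\gamma_k$. On the last arc $Y$ grows exponentially in $s$ and $0<X-\gamma\le C/Y$. Together with \eqref{XY}, this gives (iii).
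\end{proof}

\section{Construction of special solutions}\label{secspecial}

\subsection{Main result on special solutions}
Fix $k$. Let $\gamma=\gamma_k$ and $f$ be given by Proposition \ref{profiles}, and let $\alpha,\beta,\nu$ be as in \eqref{exps}.

\begin{thm}\label{special}
There are $T,\xi_2>0$ and $c_*\in(0,1)$, with $\xi_2T^\beta<1$, such that the following holds for every $R\ge1$. There is a $k$-solution $g$ on $[0,R]\times[0,T)$, with smooth initial map and $g(R,\cdot)$ constant, such that:
\begin{itemize}
\item[(i)] $(T-t)^\nu g_r(0,t)\to4$ as $t\to T$, and $r^{-\gamma}(\pi-g(r,T))\to c_f$ as $r\to0$;
\item[(ii)] $|g-\pi|\ge c_*\min(1,r^\gamma)$ for $r\ge\xi_2(T-t)^\beta$;
\item[(iii)] at $t=0$, $g\le r/c_*$ and $|g-\pi|+|g_s|\ge c_*$.
\end{itemize}
\end{thm}

The case $R=1$ is Theorem \ref{main}(ii). We use the similarity variables
$$\tau=-\log(T-t),\qquad\tau_0=-\log T,\qquad\eps=e^{-\alpha\tau},\qquad2\cot(g/2)=\eps\,w(\xi,\tau),$$
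and in these variables $s=\log\xi$. By \eqref{eqv},
\begin{equation}\label{eqw}
w_\tau=\xi^{-n}q^{n-2}\bigl[A(w)-\tfrac n2\eps^2qwH^0(w,w_s)\bigr]-\beta(w_s-\gamma w),\qquad q=(1+\eps^2w^2/4)^{-1}.
\end{equation}
When $\eps$ is replaced by $0$, the profile $f$ is a steady state.

\subsection{The linearized operator}
Let $W$ be a smooth positive function that equals $|f|$ outside a compact subset of $(0,\infty)$. Linearize \eqref{eqw} at $w=f$ and $\eps=0$, and write the perturbation as $W\varphi$. We obtain
\begin{equation}\label{lin}
\varphi_\tau=\mathcal L\varphi:=\mathfrak m^{-1}(\mathfrak p\,\varphi_s)_s+\mathfrak c\,\varphi,
\end{equation}
where, with $\mathbf a=L^0_{pp}(f,f')>0$ and $\Theta=\beta\xi^n/\mathbf a$,
$$\mathfrak m=\xi^nW^2\exp\Bigl(-\int_{-\infty}^s\Theta\Bigr),\qquad\mathfrak p=\beta\,\mathfrak m/\Theta .$$
Since $A$ is homogeneous of degree $n-1$, we have $\mathfrak c=(n-2)\beta(f'/f-\gamma)$ near both ends. So $\mathfrak c$ is bounded. As $\xi\to0$, $\mathfrak m\asymp\xi^{n-2}$ and $\mathfrak p\asymp\xi^{-n}$. As $\xi\to\infty$, $\Theta\asymp\xi^{1/\beta}$ and $\mathfrak m_s/\mathfrak m=-\Theta+O(1)$.

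Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mathfrak m\,ds)$. We realize $\mathcal L$ as a self-adjoint operator with form domain $\mathcal V=\{\varphi:\int(\mathfrak p\varphi_s^2+\mathfrak m\varphi^2)ds<\infty\}$. Put $\sigma=2n-\frac52$, and note that $\sigma>n$.

\begin{lem}\label{spec}
The operator $-\mathcal L$ has an orthonormal basis of eigenfunctions $\varphi_j$, with eigenvalues $\mu_1\le\mu_2\le\cdots\to\infty$. Let $\varphi$ be a classical solution of \eqref{lin} such that, locally uniformly in $\tau$, $|\varphi|\le C(1+\xi)^C$, and $|\varphi_s|\le C\xi^\sigma$ near $\xi=0$. Then $e^{\mu_j\tau}\langle\varphi,\varphi_j\rangle$ is constant for every $j$.
\end{lem}

\begin{proof}
Near $s=-\infty$, both $1/\mathfrak p$ and $\mathfrak m$ are integrable. In particular, elements of $\mathcal V$ are bounded there by a multiple of their norm. If $\varphi$ is supported where $s$ is large, integration by parts gives $\int\Theta\mathfrak m\varphi^2\le4\int\mathfrak m|\varphi\varphi_s|$, and hence $\int\Theta\mathfrak m\varphi^2\le C\int\mathfrak p\varphi_s^2$. Since $\Theta\to\infty$, the embedding $\mathcal V\subset L^2(\mathfrak m\,ds)$ is compact. This proves the first claim.

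For the second, let $\chi$ be a cut-off at large $s$. The flux $\mathfrak p\varphi_s=O(\xi^{\sigma-n})$ vanishes at $\xi=0$. The errors caused by $\chi$ vanish in the limit, because $\mathfrak p/\mathfrak m\to0$ at infinity. Testing \eqref{lin} with $\chi^2\varphi$ therefore shows that $\varphi$ is locally square integrable in time with values in $\mathcal V$. Testing with $\chi\varphi_j$ gives the claim.
\end{proof}

\subsection{Parameters and initial data}
Choose $\mu\in(0,\alpha/2)$ that is not an eigenvalue, and let $N$ be the number of eigenvalues below $\mu$. Choose $\chi_1,\dots,\chi_N\in C_c^\infty(0,\infty)$ such that the matrix $(\langle\chi_i,\varphi_j\rangle)_{i,j\le N}$ is invertible. Put $\delta(\tau)=e^{-\mu\tau}$ and $\kappa=\mu/\beta$. For $d\in\R^N$, let $g$ be the solution given by (R1) with
$$w(\cdot,\tau_0)=f+\delta(\tau_0)\,W\sum_{i=1}^Nd_i\chi_i\qquad\text{for }r\le R.$$

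We fix below a small $\xi_1$ and a large $\xi_2$. In particular, outside $(\xi_1,\xi_2)$ we have $W=|f|$ and all $\chi_i$ vanish. Put $J=[\xi_1/2,2\xi_2]$. We say that the solution is \emph{trapped up to} $\tau_1$ if it exists on $[\tau_0,\tau_1]$ and
\begin{equation}\label{trap}
|w-f|\le\delta(\tau)\qquad\text{on }J\times[\tau_0,\tau_1].
\end{equation}
This implies $|d|\le C$. In what follows $\tau_0$ is large. Neither its size nor any constant depends on $R$, $d$ or $\tau_1$.

\subsection{Control of a trapped solution}
In the next three lemmas we assume \eqref{trap}.

\begin{lem}[intermediate region]\label{middle}
Let $J'\subset\operatorname{int}J''$ be compact intervals of $(0,\infty)$. Suppose $|w-f|\le C_0\delta$ on $J''\times[\tau_0,\tau_1]$. If $\tau_0$ is large, depending on $C_0,J',J''$, then $(w-f)/\delta$ is bounded in $C^{2+\theta,1+\theta/2}(J'\times[\tau_0,\tau_1])$ for some $\theta>0$.
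\end{lem}

\begin{proof}
Let $\psi=w-f$. Fix $\eta>0$ so small that \eqref{eqw} is smooth and uniformly parabolic on $J''$ when $|\psi|+|\psi_s|\le3\eta$. We first bound $\psi_s$ by doubling the variable, as in \cite{IL}. For $s_0$ in a fixed compact subset of the interior of $J''$, consider
$$\psi(s,\tau)-\psi(s',\tau)-\eta\bigl(|s-s'|-|s-s'|^{3/2}\bigr)-(s-s_0)^2,\qquad|s-s'|\le\tfrac14 .$$
This function is nonpositive at $\tau_0$. At a positive maximum we have $0<|s-s'|\le C\delta$ and $|s-s_0|\le C\sqrt\delta$. So $s$ and $s'$ are interior points, $|\psi_s|\le2\eta$ at both, and
$$\psi_{ss}(s)\le2-c\,\delta^{-1/2},\qquad\psi_{ss}(s')\ge c\,\delta^{-1/2}.$$
The equation gives $\psi_\tau(s)<0<\psi_\tau(s')$, which is impossible at a maximum. Hence $|\psi_s(s_0,\tau)|\le\eta$.

The H\"older estimate for the gradient and the Schauder estimates \cite{LSU} now apply, up to the initial time. They show that $\psi$ solves a linear uniformly parabolic equation with H\"older coefficients and a source of size $O(\eps^2)=o(\delta)$. The Schauder estimates for this linear equation give the lemma.
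\end{proof}

\begin{lem}[inner region]\label{inner}
Let $\varrho=(\xi^2+\eps^2/4)^{1/2}$. If $\xi_1$ is small, then for $\xi\le\xi_1$,
$$|\log(w/f)|\le C\delta,\qquad|\partial_s\log(w/f)|\le C\delta\,\xi^2\varrho^{\sigma-2}.$$
\end{lem}

\begin{proof}
Put $y=\log(\xi w)$, $y_0=\log(\xi f)$, $p=y_s$, $p_0=y_0'$, and
$$\zeta=\xi^2/\varrho^2,\qquad x=\xi^{2n-2}=\zeta^{n-1}\varrho^{2n-2}.$$
Then $\varrho_s=\zeta\varrho$ and $\zeta_s=2\zeta(1-\zeta)$. The functions $y_0$ and $p_0$ are analytic in $x$ and vanish at $x=0$. Equation \eqref{eqz} reads
$$y_\tau+\beta p-\nu=\mathcal Q[y,p]:=\zeta^{-1}\varrho^{2-2n}D_1\bigl[a(p-1)p_s-nD_2\,G(p-1)\bigr],$$
where
$$D_1=\Bigl(\frac{e^y}{\zeta+(1-\zeta)e^{2y}}\Bigr)^{n-2},\qquad D_2=\frac{(1-\zeta)e^{2y}-\zeta}{(1-\zeta)e^{2y}+\zeta}.$$
Hence $\mathcal P(p):=p_\tau+\beta p_s-\partial_s\mathcal Q[y,p]=0$. We regard $\mathcal P$ as an operator acting on $p$: after expanding $\partial_s$, we replace $y_s$ by the argument of $\mathcal P$ and treat $y$ as a given coefficient.

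Let $B=K\delta$, $\Psi=\zeta\varrho^\sigma$ and $p^\pm=p_0\pm B\Psi$. We claim that $\pm\mathcal P(p^\pm)>0$ for $\xi\le\xi_1$ as long as $|y-y_0|\le B$. The constants in the following computation do not depend on $K$, provided $B$ is small.

First, $\mathcal Q[y,p_0]=F(y,\zeta,x)$, where $F$ is smooth up to $\zeta=0$ and $\zeta=1$. The profile equation says that $F(y_0,1,x)=\beta p_0-\nu$. Since $x\le\zeta$ and $\Psi\le\zeta$,
$$\partial_s\mathcal Q[y,p_0]-\beta p_0'=O\bigl(\zeta(1-\zeta)+B\zeta\bigr),$$
where $y_s$ is replaced by $p^\pm$.

Next, $\mathcal Q[y,p^\pm]-\mathcal Q[y,p_0]=\pm B\varrho^{-1/2}\Lambda(y,\zeta,x,\pm B\Psi)$ with $\Lambda$ smooth. From $G'(-1)=-a(1)$ we get
$$\Lambda_0(\zeta):=\Lambda(0,\zeta,0,0)=a(1)\bigl[(n+2)(1-\zeta)+(n-\tfrac52)\zeta\bigr].$$
This function is positive and decreasing on $[0,1]$. So, for small $\varrho$ and $B$,
$$\partial_s(\varrho^{-1/2}\Lambda)=\zeta\varrho^{-1/2}\bigl[-\tfrac12\Lambda_0+2(1-\zeta)\Lambda_0'+o(1)\bigr]\le-c\,\zeta\varrho^{-1/2}.$$
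Finally, $(\partial_\tau+\beta\partial_s)(B\Psi)=O(B\zeta)$ and $1-\zeta\le(\eps/\varrho)^{1/2}$. Altogether,
$$\pm\mathcal P(p^\pm)\ge\zeta\varrho^{-1/2}\bigl[cB-C\eps^{1/2}-CB\varrho^{1/2}\bigr].$$
Since $\mu<\alpha/2$, this is positive if $\xi_1$ is small and $\tau_0$ is large. This proves the claim.

With $\xi_1$ fixed, Lemma \ref{middle} lets us choose $K\ge1$ such that $|p-p_0|\le B\Psi$ and $|y-y_0|\le B/4$ at $\xi=\xi_1$. At time $\tau_0$ we have $y=y_0$. By (R1), $y$ is a smooth even function of $\xi$. So on compact time intervals $p-p^\pm\to0$ as $\xi\to0$, and the linear inequality for $p-p^\pm$ has a zeroth order term of size $\xi^{-2}$ with the favourable sign. It comes from
$$\partial_s\bigl(\xi^{-2}(p_s+np)\bigr)=\xi^{-2}\bigl(p_{ss}+(n-2)p_s-2np\bigr).$$
The maximum principle gives $|p-p_0|\le B\Psi$ as long as $|y-y_0|\le B$. Since $\Psi=\partial_s(\varrho^\sigma/\sigma)$, integration from $\xi_1$ improves the latter bound to $|y-y_0|\le B/2$. By continuity, both bounds hold up to $\tau_1$.
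\end{proof}

\begin{lem}[outer region]\label{outer}
If $\xi_2$ is large, then $w/f>0$ and $|\log(w/f)|\le2\min(1,r^\kappa)$ for $\xi\ge\xi_2$ and $r\le R$. Here $r^\kappa=\delta\xi^\kappa$.
\end{lem}

\begin{proof}
We use the variables $(r,t)$ and write \eqref{eqz} as $z_t=\mathcal F(z)$. The function $z_0=\log|(T-t)^\alpha f(\xi)|$ solves the flat form of this equation. For large $\xi$ we have $e^{z_0}\asymp r^\gamma$, and $z_{0,s}$ and $z_{0,ss}$ are bounded. Put
$$\Omega=\frac{r^\kappa}{1+r^\kappa},\qquad b=\Omega\,\bigl(2-M(T-t)r^{-1/\beta}\bigr).$$
If $M\xi_2^{-1/\beta}\le1$, then $\Omega\le b\le2\Omega$ and $|b_s|+|b_{ss}|\le C\Omega$ for $\xi\ge\xi_2$, with $C$ independent of $M$.

For $z=z_0\pm b$, both $\sin h/v-1$ and $\cos h+1$ are $O(\min(1,r^{2\gamma}))$, and hence $O(\Omega)$. Since $r^{-n}e^{(n-2)z_0}\asymp r^{-1/\beta}$,
$$|\mathcal F(z_0\pm b)-z_{0,t}|\le C_1\Omega\,r^{-1/\beta},\qquad b_t=M\Omega\,r^{-1/\beta}.$$
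Take $M=C_1$, and then $\xi_2$ large. Then $z_0+b$ is a supersolution and $z_0-b$ is a subsolution.

At $t=0$ we have $z=z_0$. At $r=R$ we have $|z-z_0|\le CT\le\frac12\le b$. At $\xi=\xi_2$, \eqref{trap} gives $|z-z_0|\le2\delta/|f(\xi_2)|\le\frac12\delta\xi_2^\kappa\le b$. We conclude by Lemma \ref{comp}.
\end{proof}

By these lemmas and Lemma \ref{grad}, a trapped solution satisfies the continuation criterion in (R1) on bounded intervals of $\tau$. Put $\varphi=(w-f)/W$, extended by $0$ for $r>R$. Then
\begin{equation}\label{phibd}
|\varphi|\le C\delta(1+\xi^\kappa),\qquad|\varphi_s|\le C\delta\varrho^\sigma\ \text{ for }\xi\le\xi_1 .
\end{equation}

\subsection{The a priori estimate and the topological argument}
Define
$$P(d,\tau_1)=\bigl(\langle\varphi(\tau_1),\varphi_j\rangle\bigr)_{j\le N}.$$

\begin{prop}\label{key}
Let $\tau_0$ be large. If the solution is trapped up to $\tau_1$ and $P(d,\tau_1)=0$, then the inequality in \eqref{trap} is strict.
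\end{prop}

\begin{proof}
Otherwise there is a sequence of such solutions, with $\tau_0\to\infty$, for which equality holds at some point of $J$ at a time $\tau_*\in[\tau_0,\tau_1]$. Along a subsequence, $\tau_0-\tau_*\to\tau_-\in[-\infty,0]$ and $\tau_1-\tau_*\to\tau_+\in[0,\infty]$.

By \eqref{phibd} and Lemma \ref{middle}, we may assume that $\varphi(\cdot,\tau_*+\cdot)/\delta(\tau_*)$ converges locally uniformly, finite endpoints included, to a solution $\bar\varphi$ of \eqref{lin}. It satisfies
$$\bar\varphi(\cdot,0)\not\equiv0,\qquad|\bar\varphi|\le Ce^{-\mu\tau}(1+\xi^\kappa),\qquad|\bar\varphi_s|\le Ce^{-\mu\tau}\xi^\sigma\ \text{ for }\xi\le\xi_1 .$$
By Lemma \ref{spec}, $b_j(\tau):=\langle\bar\varphi,\varphi_j\rangle=b_j(0)e^{-\mu_j\tau}$. Also $|b_j(\tau)|\le Ce^{-\mu\tau}$.

Let $j\le N$. If $\tau_+=\infty$, this bound forces $b_j=0$. If $\tau_+<\infty$, then $P=0$ and dominated convergence give $b_j(\tau_+)=0$, so again $b_j=0$.

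Let $j>N$. If $\tau_-=-\infty$, the bound forces $b_j=0$. If $\tau_-$ is finite, then $\bar\varphi(\cdot,\tau_-)$ is a combination of the $\chi_i$ that is orthogonal to $\varphi_1,\dots,\varphi_N$. So it vanishes, and again $b_j=0$.

Hence $\bar\varphi(\cdot,0)\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Let $\mathcal U$ be the set of pairs $(d,\tau_1)$ for which the solution is trapped up to $\tau_1$ with strict inequality. It is relatively open in $\R^N\times[\tau_0,\infty)$, and its slices $\mathcal U_{\tau_1}$ are bounded and decreasing. On $\overline{\mathcal U}$ the solution is still trapped and $P$ is continuous. By Proposition \ref{key}, $P\ne0$ on $\overline{\mathcal U}\setminus\mathcal U$.

The map $P(\cdot,\tau_0)$ is a linear isomorphism, and $0\in\mathcal U_{\tau_0}$. By homotopy invariance,
$$\deg(P(\cdot,\tau_1),\mathcal U_{\tau_1},0)=\pm1\qquad\text{for all }\tau_1\ge\tau_0.$$
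So every slice is nonempty. A point in the intersection of their closures gives a solution that is trapped for all time.

By Lemmas \ref{middle}--\ref{outer}, $w$ is $C^1$-close to $f$ on $[\xi_1,\xi_2]$, and $w/f\asymp1$ elsewhere. Hence $g$ is a $k$-solution that satisfies (ii) and (iii); its extension to $t=T$ follows as in \eqref{osc}. Since $4/g_r(0,t)=(T-t)^\nu\lim_{\xi\to0}\xi w$, Lemma \ref{inner} gives the first limit in (i). Lemma \ref{outer} gives the second.
\end{proof}

\section{Comparison of two solutions relative to the pole}\label{seccount}

The next result says that if one $k$-solution starts much closer to the pole than another, then its bubble remains the smaller one.

\begin{prop}\label{three}
Let $h$ and $\tilde h$ be $k$-solutions on $[0,R]\times[t_1,T)$, with $k\ge1$. Put $U=\pi-h$ and $V=\pi-\tilde h$. Assume:
\begin{itemize}
\item[(H1)] $\sup_t|V(R,t)|<\inf_t|U(R,t)|$.
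\item[(H2)] At $t=t_1$, $\tilde h_r(0)>h_r(0)$. There are disjoint compact intervals $I_1,\dots,I_k\subset(0,R)$ around the zeros of $U$ such that $|V_r|<|U_r|$ on each $I_j$, and $|V|<|U|$ on $(0,R]$ outside their interiors.
\end{itemize}
Then $\tilde h_r(0,t)\ge h_r(0,t)$ on $[t_1,T)$, and $|V(\cdot,T)|\le|U(\cdot,T)|$ on $(0,R]$.
\end{prop}

\begin{proof}
Let $x_1<\dots<x_k$ and $\tilde x_1<\dots<\tilde x_k$ be the zeros of $U$ and $V$. Set $x_0=\tilde x_0=0$ and $x_{k+1}=\tilde x_{k+1}=R$. For $0\le j\le k$ put $A_j=[x_j,x_{j+1}]$ and $B_j=[\tilde x_j,\tilde x_{j+1}]$. Call a point \emph{matched} if it lies in $A_j\cap B_j$ for some $j$. For $t>t_1$, the zeros of $U-V$ in $(0,R]$ are isolated, by (R2) and (H1). Define
$$\mathcal I(t)=\#\{\text{matched points at which }U-V\text{ changes sign}\}+\#\{j:A_j\cap B_j=\emptyset\}.$$

{\bf Step 1.} \emph{$\mathcal I$ is nonincreasing.}
Fix $t_0>t_1$, and choose $r_1<\min(x_1,\tilde x_1)$ with $U\ne V$ at $(r_1,t_0)$. Surround each zero of $(U-V)(\cdot,t_0)$ in $(r_1,R)$ by a short interval. For $t$ close to $t_0$, all zeros lie in these intervals or in $[0,r_1)$, and all points of $[0,r_1]$ are matched. There are four possibilities for the zero at the centre of a short interval.
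\begin{itemize}
\item It is not a zero of $U$. Then all points of the interval are matched, or none is.
\item It equals $x_j=\tilde x_j$. At a nearby zero of $U-V$, the functions $U$ and $V$ have the same sign. So every such zero is matched.
\item It equals $x_i=\tilde x_j$ with $|i-j|\ge2$. Then no point of the interval is matched.
\item It equals $x_{j+1}=\tilde x_j$, or symmetrically $\tilde x_{j+1}=x_j$. Then $U$ and $V$ have opposite slopes. So $U-V$ has exactly one zero, which is simple and lies between those of $U$ and $V$. It is matched if and only if $A_j\cap B_j\ne\emptyset$. This zero and the index $j$ together contribute exactly $1$ to $\mathcal I$.
\end{itemize}
Whether $A_j\cap B_j$ is empty can change only in the last case. Thus, near $t_0$, $\mathcal I$ is a constant plus the numbers of sign changes of $U-V$ on $[0,r_1]$ and on some of the short intervals. Each of these numbers is nonincreasing, by the zero number property.

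It also follows that, if $\mathcal I$ is finite and constant, the number of sign changes on $[0,r_1]$ is locally constant in time. In that case the sign of $U-V$ immediately to the right of $r=0$ does not change.

\smallskip
{\bf Step 2.} \emph{If (H2) holds at some time, then $\mathcal I\le k$ at that time.}
The function $U-V$ has exactly $k$ zeros in $(0,R]$, one point $z_j$ in each $I_j$. Between $z_j$ and $x_j$, the functions $U$ and $U-V$ have opposite signs. So either $z_j=x_j$, or $V\ne0$ on the closed interval between them.

If $B_j$ lies strictly to the left of $A_j$, it follows that $z_j>\tilde x_{j+1}$. Since $z_j\in A_{j-1}\cup A_j$, this zero is not matched. In the same way, if $B_j$ lies strictly to the right of $A_j$, then $z_{j+1}$ is not matched. No zero is obtained twice, since $\tilde x_{j+1}<x_j<\tilde x_{j-1}$ is impossible. Hence $\mathcal I\le k$.

\smallskip
{\bf Step 3.} \emph{Shifting time.}
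Replace $V(\cdot,t)$ by $V(\cdot,t+\eta)$, with $\eta>0$ small. Then (H1) is preserved. Condition (H2) is open in $C^1$, so it holds for $t$ close to $t_1$. Hence $\mathcal I\le k$ on $(t_1,T-\eta)$.

For $t$ close to $T-\eta$ we have $\tilde x_k<x_1$. Then $A_j\cap B_j=\emptyset$ for $1\le j\le k-1$. On $A_k\subset B_k$, the function $|U|-|V|$ goes from a negative value to a positive one. So $\mathcal I\ge k$ at such times, and therefore $\mathcal I\equiv k$. By Step 1, $U-V$ remains positive immediately to the right of $0$. Thus $\tilde h_r(0,t+\eta)\ge h_r(0,t)$, and we let $\eta\to0$.

Finally, suppose $|V(r_0,T)|>|U(r_0,T)|$ for some $r_0$. Shift $U$ instead of $V$. As before $\mathcal I\le k$. For small $\eta$ and $t$ close to $T-\eta$, we have $x_k<\tilde x_1\le\tilde x_k<r_0$. Again $k-1$ intersections $A_j\cap B_j$ are empty. On $B_k\subset A_k$, the function $|U|-|V|$ is positive at $\tilde x_k$, negative at $r_0$ and positive at $R$. So $\mathcal I\ge k+1$, a contradiction.
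\end{proof}

\section{Complete classification: proof of Theorem \ref{main}{\rm(i)}}\label{secclass}

Let $h$ and $k$ be as in Lemma \ref{one} and Proposition \ref{ksol}. Write $\gamma=\gamma_k$ and $\nu=\nu_k$. We translate the special solutions of Theorem \ref{special} in time, so that they also blow up at $T$. For $\ell>0$ put
$$h^\ell(r,t)=h\bigl(\ell r,\,T-\ell^n(T-t)\bigr).$$
Fix $t_1<T$ and $\rho>0$, and let $\ell\to0$. By \eqref{osc}, the bound $|h_s|\le C$ and (R3),
\begin{equation}\label{zoom1}
\sup_{\rho\le r\le1/\ell,\ t_1\le t<T}|h^\ell(r,t)-h(\ell r,T)|\to0,\qquad h^\ell(\cdot,t_1)\to\pi\ \text{ in }C^1_{loc}(0,\infty).
\end{equation}
By Lemma \ref{one}(a),(b), there is $c_0\in(0,1)$, independent of $\rho$, such that for small $\ell$
\begin{equation}\label{zoom2}
c_0\,r/\rho\le h^\ell(r,t_1)\le3\pi/2\qquad\text{on }[0,\rho].
\end{equation}
The same statements hold for the special solution with $R=1$.

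\smallskip
{\bf Step 1.} \emph{Upper bound for $h_r(0,t)$.}
Choose $R_0$ and $t_1$ so that $h$ is a $k$-solution on $[0,R_0]\times[t_1,T)$. Let $g$ be the special solution with $R=1$. The zeros of $g^\ell-\pi$ lie below $\xi_2\ell^{n\beta-1}(T-t)^\beta$, and $n\beta>1$. So $g^\ell$ is a $k$-solution on the same cylinder when $\ell$ is small.

We have $h(r,t_1)\le Cr$. Choose $\rho$ with $C\rho<c_0$. Then \eqref{zoom2} for $g$ gives $g^\ell_r(0,t_1)>h_r(0,t_1)$, and $|g^\ell-\pi|<|h-\pi|$ on $(0,\rho]$ at time $t_1$. The rest of (H2), and (H1), follow from \eqref{zoom1} for $g$. Proposition \ref{three} with $\tilde h=g^\ell$ and Theorem \ref{special}(i) give, for small $T-t$ and $r$,
\begin{equation}\label{upper}
h_r(0,t)\le C(T-t)^{-\nu},\qquad|h(r,T)-\pi|\ge c\,r^\gamma .
\end{equation}

{\bf Step 2.} \emph{Lower bound for $h_r(0,t)$.}
Take $R_0$ as in Proposition \ref{ksol}, so small that $|h(\cdot,T)-\pi|<c_*/4$ on $(0,R_0]$. Let $g$ be the special solution with $R=R_0/\ell$, and let $t_1$ be its initial time. Neither $t_1$ nor $c_*$ depends on $\ell$. Fix $\rho<c_0c_*$.

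For small $\ell$, $h^\ell$ is a $k$-solution on $[0,R]\times[t_1,T)$. By \eqref{zoom1},
$$|h^\ell-\pi|<c_*/3\ \text{ on }[\rho,R]\times[t_1,T),\qquad|h^\ell_s(\cdot,t_1)|<c_*/3\ \text{ on }[\rho,1].$$
Let $I_j$ be the components of $\{|g(\cdot,t_1)-\pi|\le c_*/2\}$. By Theorem \ref{special}(ii),(iii), they lie in $(\rho,1)$, $|g_s|\ge c_*/2$ on them, and each contains one zero of $g-\pi$. Together with \eqref{zoom2}, this verifies (H1) and (H2) with $g$ in the role of $h$ and $h^\ell$ in the role of $\tilde h$. Hence
\begin{equation}\label{lower}
h_r(0,t)\ge c(T-t)^{-\nu},\qquad|h(r,T)-\pi|\le Cr^\gamma .
\end{equation}

{\bf Step 3.} \emph{Existence of the limits.}
Let $g$ be the special solution with $R=1$. For every $\ell>0$,
\begin{equation}\label{family}
(T-t)^\nu g^\ell_r(0,t)\to4\ell^{1-n\nu},\qquad r^{-\gamma}\bigl(\pi-g^\ell(r,T)\bigr)\to c_f\ell^\gamma .
\end{equation}
Therefore, for all but at most two values of $\ell$, we can find a small $R'$ and a time $t'$ close to $T$ such that
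$$h\ne g^\ell\ \text{ on }\{R'\}\times[t',T],\qquad h_r(0,t')\ne g^\ell_r(0,t').$$
By (R2), $h-g^\ell$ has finitely many sign changes on $(0,R')$ at time $t'$. Their number is then eventually constant, and it is finite at $t=T$. Hence $h_r(0,t)-g^\ell_r(0,t)$ does not change sign for $t$ close to $T$, and $h(r,T)-g^\ell(r,T)$ does not change sign for small $r$.

As $\ell$ varies, the absolute values of the limits in \eqref{family} cover $(0,\infty)$. So $(T-t)^\nu h_r(0,t)$ and $r^{-\gamma}|h(r,T)-\pi|$ cannot have different upper and lower limits. By \eqref{upper} and \eqref{lower}, their limits are positive and finite. Beyond its $k$-th zero, $h-\pi$ has the sign $(-1)^{k-1}$. This proves \eqref{rate}.

\smallskip
{\bf Step 4.} \emph{The bubble.}
A nonconstant regular steady state with $h(0)=0$ has $H\equiv0$, so it equals $\pm Q_\lambda$. For these maps, $|\nabla u|$ attains its maximum $2\sqrt n/\lambda$ at the origin.

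Let $M(t)=\max_{t'\le t}\|\nabla u(t')\|_\infty$. For $t_i\to T$, consider the maps $u(x/M(t_i),t_i+t/M(t_i)^n)$ for $t\le0$. By (R3), a subsequence converges locally uniformly together with its gradient. The limit is stationary, because $\mathcal D(t)\to0$.

Suppose first that $M(t_i)=\|\nabla u(t_i)\|_\infty$. Since $r|\nabla u|\le C$, the rescaled maximum points stay bounded. The limit is then a bubble, and $|\nabla u(0,t_i)|/M(t_i)\to1$. By \eqref{rate}, $|\nabla u(0,t)|=2\sqrt n/\lambda(t)$ is asymptotic to an increasing function. It follows that $|\nabla u(0,t)|/M(t)\to1$ as $t\to T$ without restriction. This proves the first part of \eqref{bubble}. It also shows that $h(\lambda(t)\,\cdot,t)\to Q_1$ locally uniformly.

\smallskip
{\bf Step 5.} \emph{The neck.}
Let $t_1$ be as in Step 1, and let $x_1(t)$ be the first zero of $h-\pi$. We claim that $h(\cdot,t)\ge Q_{\lambda(t)}$ on $[0,x_1(t)]$ for $t$ close to $T$.

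For all small $\lambda'$, the set $\{r<x_1(t_1):h(r,t_1)<Q_{\lambda'}(r)\}$ is an interval $(0,r')$. Let $\lambda'>\lambda(t)$ be small, and suppose $h(r,t)<Q_{\lambda'}(r)$ for some $r<x_1(t)$. The component of $\{h<Q_{\lambda'}\}$ through $(r,t)$ stays to the left of the curve $x_1$. By Lemma \ref{comp}, it contains a path from $(r,t)$ to $(0,r')\times\{t_1\}$. At time $t$ we have $h>Q_{\lambda'}$ immediately to the right of $0$. The corresponding component of $\{h>Q_{\lambda'}\}$ lies to the left of the path, so it cannot meet the parabolic boundary. This contradicts Lemma \ref{comp}. Letting $\lambda'\to\lambda(t)$ proves the claim.

Given $\delta\in(0,1)$, Lemma \ref{one}(a),(c) shows that near $(0,T)$ we have $h<\pi+\delta$, and $h>\pi-\delta$ for $r\ge x_1(t)$. With the claim and Step 4, this gives $h(r,t)-Q_{\lambda(t)}(r)\to0$ as $(r,t)\to(0,T)$. Away from the origin, $h(\cdot,t)\to h(\cdot,T)$ and $Q_{\lambda(t)}\to\pi$ uniformly. This proves the second part of \eqref{bubble} and completes the proof of Theorem \ref{main}. \qed

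\end{document}
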